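\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\eps}{\epsilon}
\newcommand{\TF}{\mathsf{T}}
\newcommand{\bTF}{\underline{\mathsf{T}}}
\newcommand{\IMM}{\mathrm{IMM}}
\newcommand{\per}{\mathrm{per}}

\swapnumbers
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\title{No chasm at depth three in small characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
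\maketitle

\begin{abstract}
Over a fixed finite field, depth-three circuits for the $m\times m$ determinant have size $2^{\Omega(m)}$ (Grigoriev--Karpinski, STOC'98). In characteristic zero, size $2^{O(\sqrt m\log m)}$ suffices (Gupta--Kamath--Kayal--Saptharishi, FOCS'13). We settle the case of infinite fields of small characteristic, such as $\overline{\F}_2$.

Dutta, Gesmundo, Ikenmeyer, Jindal and Lysikov control limits of products of affine linear polynomials through the Newton identities. We apply this idea in characteristic $p$ with $p$-th powers as scalars, where only $p$ power sums remain. This has two consequences, valid over every field of characteristic $p$.

1. Depth-three circuits need top fan-in $2^{\Omega(m/p)}$ for the determinant and the permanent, and $2^{\Omega(N/p)}$ for a read-once formula in $N$ variables. The degree of the circuit is unrestricted and approximation is allowed.

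2. The border top fan-in of an entry of the product of $d$ matrices of size $n\times n$ is $n^{\Theta(d/p)}$ once $d/p$ exceeds an absolute constant. Over infinite fields with $p\le\sqrt d$, the depth-three circuit size is $n^{\Theta(d/p)}$ as well.
\end{abstract}

\noindent{\footnotesize {\em 2020 Math.\ Subj.\ Class.}: 68Q17, 68Q06, 05E05, 13A35}

\section{Introduction}\label{sec:intro}

A depth-three circuit writes a polynomial as a sum of products of affine linear polynomials. Lower bounds for this model are a long-standing benchmark in algebraic complexity theory, and its power is known to depend on the ground field. In this work we show that exponential lower bounds, previously known for fields of bounded cardinality, hold for all fields of bounded positive characteristic.

Let $\F$ be a field and let $f\in\F[\x]=\F[x_1,\dots,x_N]$. The \emph{top fan-in} of $f$, denoted $\TF(f)$, is the least $k$ for which
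\begin{equation}\label{eq:sps}
f=\sum_{i=1}^k\prod_{j=1}^{D_i}u_{ij},\qquad \deg u_{ij}\le 1 .
\end{equation}
The numbers $D_i$ are not restricted. The \emph{size} of the circuit \eqref{eq:sps} is its number of wires, which is at least $k$. We write $f\simeq g$ if $g\in\F[[\eps]][\x]$ and $g|_{\eps=0}=f$. The \emph{border top fan-in} $\bTF(f)$ is the least $k$ such that $f\simeq g$ for some $g$ of top fan-in $k$ over the field $\F((\eps))$. Thus $\bTF(f)\le\TF(f)$.

Two opposite behaviours are known. Over a fixed finite field, Grigoriev and Karpinski \cite{GK98} proved that the determinant $\det_m$ requires depth-three circuits of size $2^{\Omega(m)}$. Over $\Q$, Gupta, Kamath, Kayal and Saptharishi \cite{GKKS16} found circuits of size $2^{O(\sqrt m\log m)}$. More generally, they obtained size $N^{O(\sqrt d)}$ for polynomials of degree $d$ with polynomial-size branching programs, a phenomenon called the \emph{chasm at depth three}. Kumar \cite{Kum20} went further and showed that $\bTF(f)\le2$ for every homogeneous $f$ over $\C$.

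The lower bound evaluates the circuit at the points of a small field, and the upper bounds divide by large factorials. Neither argument applies to a field such as $\overline{\F}_2$ or $\F_2(z)$, and it has been open which behaviour occurs there. Our main result answers this question.

\begin{theorem}[Exponential lower bounds]\label{thm:main}
Let $\F$ be any field of characteristic $p>0$. Then
\[
\bTF({\det}_m)\ \ge\ 2^{\frac12\lfloor m/(800p)\rfloor}
\qquad\text{and}\qquad
\bTF(\per_m)\ \ge\ 2^{\frac12\lfloor m/(800p)\rfloor}.
\]
Moreover, let $L=800p$ and $a\ge1$. The product of binomials
$B=\prod_{b=1}^a(x_{b1}\cdots x_{bL}+y_{b1}\cdots y_{bL})$
has $N=2aL$ variables and satisfies $\bTF(B)\ge 2^{N/(3200p)}$.
\end{theorem}

Ryser's formula \cite{Rys63} is a depth-three circuit of size $O(m^22^m)$ for the permanent, and every multilinear polynomial is a sum of at most $2^N$ monomials. So for fixed $p$ the bounds for $\per_m$ and $B$ are optimal up to the constant in the exponent.

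\begin{corollary}[No chasm]\label{cor:nochasm}
Fix a prime $p$. Over every field of characteristic $p$, the depth-three circuit size of $\per_m$ is $2^{\Theta(m)}$. There are multilinear polynomials in $N$ variables that have read-once formulas and whose depth-three circuit size is $2^{\Theta(N)}$.
\end{corollary}

The factor $1/p$ in the exponent cannot be avoided. Let $\IMM_{n,d}$ be the $(1,1)$ entry of a product of $d$ matrices of size $n\times n$ whose entries are distinct variables. For this polynomial we find the dependence on $n$, $d$ and $p$ simultaneously.

\begin{theorem}[Iterated matrix multiplication]\label{thm:imm}
Let $\F$ have characteristic $p>0$ and let $n\ge2$. Then
\[
\max\Big\{\,n^{\frac12\lfloor d/(800p)\rfloor},\ \big(\sqrt n/32\big)^{\lfloor d/(2p)\rfloor}\Big\}
\ \le\ \bTF(\IMM_{n,d})\ \le\ (2n)^{\lceil d/p\rceil}.
\]
If $\F$ is infinite and $p\le\sqrt d$, then the depth-three circuit size of $\IMM_{n,d}$ is $n^{\Theta(d/p)}$, with absolute implied constants.
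\end{theorem}

The size therefore decreases from $n^{\Theta(d)}$ in characteristic two to the value $n^{O(\sqrt d)}$ of the chasm, which it reaches when $p$ is of order $\sqrt d$. The proofs have three parts:
\begin{itemize}
\item Section~\ref{sec:newton} truncates the Newton identities and derives a rank bound for sums of products.
\item Section~\ref{sec:lower} evaluates this bound on products of sums of monomials.
\item Section~\ref{sec:upper} adapts Kumar's construction and gives the upper bounds.
\end{itemize}

\subsection{Products of sums of monomials}

Our method allows factors of higher degree. Let $\TF_t$ and $\bTF_t$ be defined like $\TF$ and $\bTF$, with the condition $\deg u_{ij}\le t$ in \eqref{eq:sps}, where $t\ge1$. We call $g$ a \emph{restriction} of $f$ if it arises from $f$ by substituting affine linear polynomials for the variables. Substituting into the circuit shows that then $\bTF_t(g)\le\bTF_t(f)$.

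All lower bounds in this paper come from the family
\[
G_{n,L,a}\ =\ \prod_{b=1}^a\ \sum_{i=1}^n\ \prod_{j=1}^L x_{bij},
\]
which has degree $aL$ and $anL$ variables. Multiplying out gives $\TF(G_{n,L,a})\le n^a$. The behaviour of this family changes exactly when $L$ passes the characteristic, and for large $L$ multiplying out is nearly optimal.

\begin{theorem}[The threshold at degree $p$]\label{thm:threshold}
Let $\F$ have characteristic $p>0$, let $n\ge2$ and $a\ge1$, and put $G=G_{n,L,a}$.
\begin{enumerate}
\item[(i)] If $L\le p$, then $\bTF(G)\le 2^a$.
\item[(ii)] If $L>p$, then $\bTF(G)\ge\big(\tfrac12(1-\tfrac1p)^{L-1}\,n^{(L-p)/(L-1)}\big)^a$.
\item[(iii)] If $0<\delta\le1$ and $L\ge100\,p\,t^2/\delta^3$, then $\bTF_t(G)\ge n^{(1-\delta)a}$.
\end{enumerate}
\end{theorem}

\subsection{Newton identities with $p$-th powers as scalars}

The starting point is the converse to Kumar's theorem proved by Dutta, Gesmundo, Ikenmeyer, Jindal and Lysikov \cite{DGIJL22}. They use the Newton identities to exchange a product $T=\prod_j(1+\ell_j)$ for the power sums of the linear forms $\ell_j$. They then show that the exchange is compatible with limits. In differential form, with $\partial_i=\partial/\partial x_i$, the identities read
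\begin{equation}\label{eq:newton}
\partial_iT\ =\ T\cdot\sum_{r\ge0}(-1)^r\sum_j(\partial_i\ell_j)\,\ell_j^{\,r}.
\end{equation}
To recover their usual form, multiply by $x_i$, sum over $i$, and compare homogeneous components. Over $\C$, power sums of every degree take part in \eqref{eq:newton}, and this is what makes Kumar's model universal.

In characteristic $p$ we have $(1+\ell)\sum_{r<p}(-\ell)^r=1+\ell^p$, so \eqref{eq:newton} becomes the finite identity
\begin{equation}\label{eq:newtonp}
\partial_iT\ =\ T\cdot\sum_{r=0}^{p-1}(-1)^r\sum_j\frac{\partial_i\ell_j}{1+\ell_j^{\,p}}\;\ell_j^{\,r}.
\end{equation}
The weights in these power sums are functions of $x_1^p,\dots,x_N^p$, so they are constants for every $\partial_i$. If we regard them as scalars, then $T$ behaves like the exponential of a polynomial of degree at most $p$, however many factors it has. Such functions have few shifted partial derivatives. We therefore count shifted partial derivatives over the field $\F(x_1^p,\dots,x_N^p)$ instead of over $\F$.

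\subsection{Related work and context}

Nisan and Wigderson \cite{NW97} proved exponential lower bounds for homogeneous depth-three circuits. Without homogeneity, over a fixed finite field, the bound of \cite{GK98} was followed by a bound $2^{\Omega(N)}$ for explicit functions \cite{GR00} and a bound $2^{\Omega(n\log n)}$ for iterated matrix multiplication \cite{CM17}. These results are the closest to ours in form. Their exponents deteriorate with the cardinality of the field, whereas ours depend only on its characteristic.

Over infinite fields, the best bounds were for a long time nearly quadratic \cite{SW01} and then nearly cubic \cite{KST16}. Limaye, Srinivasan and Tavenas \cite{LST21} proved the superpolynomial bound $n^{\Omega(\sqrt d)}$ for $\IMM_{n,d}$ when $d$ is at most a small multiple of $\log n$, in zero or large characteristic. Forbes \cite{For24} extended it to all fields. A recent preprint \cite{Ope26} proves that, in characteristic zero, syntactically homogeneous depth-five circuits for $\IMM_{n,n}$ have at least $n^{\sqrt n/400}$ gates. Depth-three circuits are converted to that model by the homogenization of \cite{SW01}. By \cite{GKKS16}, no argument that is valid in characteristic zero can exceed $n^{O(\sqrt d)}$ for $\IMM_{n,d}$. To our knowledge, Theorems~\ref{thm:main} and~\ref{thm:imm} are the first lower bounds for general depth-three circuits over an infinite field that pass this limit. They say nothing in characteristic zero.

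For border complexity over $\C$, logarithmic derivatives were used in \cite{DDS21,DS22} to study circuits of constant top fan-in. Orzel \cite{Orz25} showed that Kumar's theorem and the universality of Shpilka's symmetric model \cite{Shp02} both fail in positive characteristic. His lower bound on the border top fan-in is linear in the number of variables, and Theorem~\ref{thm:main} raises it to an exponential one. The factorials that decide between the two sides of Theorem~\ref{thm:threshold} also appear in the Binet--Minc identity used in \cite{For24}.

Shifted partial derivatives are due to Kayal \cite{Kay12}. They were developed for depth four in \cite{GKKS14,FLMS15}, and the use of derivatives whose monomials are far apart goes back to that line of work. Measuring a function against the low-degree part of a finite-dimensional algebra follows Smolensky \cite{Smo87}. The estimate in Section~\ref{subsec:long} is the Bhattacharyya bound of coding theory. Our contribution is the change of scalars, which makes these tools applicable to products of unbounded length.

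\section{Newton identities in positive characteristic}\label{sec:newton}

This section turns \eqref{eq:newtonp} into a lower bound criterion for $\bTF_t$. We first bound the derivatives of a single product, then pass to sums and limits, and finally specialize to polynomials that have many monomials among their derivatives.

From now on $\F$ has characteristic $p>0$. Put
\[
K=\F(x_1,\dots,x_N),\qquad K_0=\F(x_1^p,\dots,x_N^p),\qquad \Gamma=(\Z/p\Z)^N .
\]
We represent $\gamma\in\Gamma$ by a vector with entries in $\{0,\dots,p-1\}$. We write $|\gamma|$ for the sum of these entries and $\x^\gamma$ for the corresponding monomial. The $p^N$ monomials $\x^\gamma$ form a basis of $K$ over $K_0$. For an integer $w$, define
\[
K_{\le w}=\operatorname{span}_{K_0}\{\x^\gamma : |\gamma|\le w\},\qquad
h(w)=\dim_{K_0}K_{\le w}=\#\{\gamma\in\Gamma:|\gamma|\le w\}.
\]
For $I=(i_1,\dots,i_a)\in[N]^a$, let $\partial_I=\partial_{i_1}\cdots\partial_{i_a}$.

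\begin{lemma}\label{lem:filtration}
The following statements hold.
\begin{enumerate}
\item[(i)] Polynomials of degree at most $w$ lie in $K_{\le w}$, and $K_{\le w}\cdot K_{\le w'}\subseteq K_{\le w+w'}$.
\item[(ii)] Each $\partial_i$ is $K_0$-linear and maps $K_{\le w}$ into $K_{\le w-1}$.
\item[(iii)] For every $u\in K$ we have $u^p\in K_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Reducing the exponents of a monomial modulo $p$ divides it by an element of $K_0$ and does not increase its degree. This gives (i). Part (ii) follows from $\partial_i(x_j^p)=0$, and part (iii) from the additivity of the $p$-th power map.
\end{proof}

The next statement is \eqref{eq:newtonp} for general factors and for derivatives of all orders.

\begin{proposition}[Truncated Newton identities]\label{pro:newton}
Let $T=u_1\cdots u_D$ with nonzero $u_j\in K_{\le t}$. Then
\[
\partial_IT\ \in\ T\cdot K_{\le a(pt-1)}\qquad\text{for all $a\ge0$ and all $I\in[N]^a$.}
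\]
\end{proposition}
\begin{proof}
By the product rule, $\partial_iT=T\,\omega_i$, where
\[
\omega_i=\sum_{j=1}^D\frac{\partial_iu_j}{u_j}=\sum_{j=1}^D\frac1{u_j^{\,p}}\cdot u_j^{\,p-1}\,\partial_iu_j .
\]
By Lemma~\ref{lem:filtration}, we have $1/u_j^p\in K_0$ and $u_j^{p-1}\partial_iu_j\in K_{\le(p-1)t+t-1}$. Hence $\omega_i\in K_{\le pt-1}$. For $v\in K_{\le w}$ it follows that
\[
\partial_i(Tv)=T\,(\omega_iv+\partial_iv)\ \in\ T\cdot K_{\le w+pt-1}.
\]
The claim follows by induction on $a$, starting from $v=1$.
\end{proof}

\begin{definition}
For $f\in\F[\x]$ and integers $a,w\ge0$, set
\[
\mu_{a,w}(f)=\dim_{K_0}\operatorname{span}_{K_0}\{\x^\gamma\,\partial_If\ :\ |\gamma|\le w,\ I\in[N]^a\}.
\]
\end{definition}

\begin{theorem}[Border rank inequality]\label{thm:rank}
For all $f\in\F[\x]$ and all $a,w\ge0$,
\[
\mu_{a,w}(f)\ \le\ \bTF_t(f)\cdot h\big(w+a(pt-1)\big).
\]
\end{theorem}
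\begin{proof}
First let $f=T_1+\dots+T_k$, where each $T_i$ is a product of nonzero polynomials of degree at most $t$. By Lemma~\ref{lem:filtration}(i) and Proposition~\ref{pro:newton}, every $\x^\gamma\partial_If$ with $|\gamma|\le w$ lies in
\[
T_1\cdot K_{\le w+a(pt-1)}+\dots+T_k\cdot K_{\le w+a(pt-1)}.
\]
This space has dimension at most $k\,h(w+a(pt-1))$ over $K_0$. So the inequality holds with $\TF_t$ in place of $\bTF_t$, over every field of characteristic $p$.

To pass to the limit, we express $\mu_{a,w}$ as a rank. For a polynomial $g$, write
\[
\x^\gamma\partial_Ig=\sum_{\eta\in\Gamma}M(g)_{(\gamma,I),\eta}\;\x^\eta ,
\]
where the entries of the matrix $M(g)$ are polynomials in $x_1^p,\dots,x_N^p$. Then $\mu_{a,w}(g)$ is the rank of $M(g)$. The coefficients of these entries are integer multiples of coefficients of $g$, by a rule that does not depend on the field.

Now let $f\simeq g$, where $\TF_t(g)=k$ over $\F((\eps))$. The entries of $M(g)$ lie in $\F[[\eps]][x_1^p,\dots,x_N^p]$, and $M(f)=M(g)|_{\eps=0}$. A nonzero minor of $M(f)$ therefore comes from a nonzero minor of $M(g)$. The first paragraph, applied over $\F((\eps))$, bounds the rank of $M(g)$ by $k\,h(w+a(pt-1))$. The same bound follows for $M(f)$.
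\end{proof}

\begin{remark}
The minors of $M(f)$ give polynomial equations in the coefficients of $f$. Hence the lower bounds below also hold if approximation is defined by Zariski closure. For example, let $\F$ be algebraically closed and let $D\ge m$ be arbitrary. If the padded form $x_0^{D-m}\det_m$ lies in the $k$-th secant variety of the Chow variety of degree $D$, then setting $x_0=1$ shows that $k\ge2^{\frac12\lfloor m/(800p)\rfloor}$.
\end{remark}

\subsection{Monomial derivatives}

It is convenient to average Theorem~\ref{thm:rank} over $w$ with geometric weights. For $0<\theta<1$, consider the probability distribution
\[
\pi_\theta(\eta)=\frac{\theta^{|\eta|}}{(1+\theta+\dots+\theta^{p-1})^N}
\]
on $\Gamma$. Its coordinates are independent and identically distributed. We use the same symbol for every number of coordinates.

\begin{proposition}\label{pro:criterion}
Let $f\in\F[\x]$ and let $C\subseteq\Gamma$ be nonempty. Suppose that for each $c\in C$ there is an $I\in[N]^a$ with $\partial_If=\x^c$. Then for all $0<\theta<1$,
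\[
\bTF_t(f)\ \ge\ \theta^{\,a(pt-1)}\sum_{\eta\in\Gamma}\ \max_{c\in C}\ \pi_\theta(\eta-c),
\]
where $\eta-c$ is computed in $\Gamma$.
\end{proposition}
\begin{proof}
Put $k=\bTF_t(f)$, $e=a(pt-1)$ and $\Delta(\eta)=\min_{c\in C}|\eta-c|$. The product $\x^{\eta-c}\,\x^c$ is a nonzero $K_0$-multiple of the basis element $\x^\eta$. So the span defining $\mu_{a,w}(f)$ contains $\x^\eta$ whenever $\Delta(\eta)\le w$. Theorem~\ref{thm:rank} gives
\[
\#\{\eta:\Delta(\eta)\le w\}\ \le\ k\cdot\#\{\eta:|\eta|\le w+e\}\qquad\text{for all }w\ge0.
\]
Multiply by $(1-\theta)\theta^w$ and sum over $w\ge0$. Since $(1-\theta)\sum_{w\ge w_0}\theta^w=\theta^{w_0}$, the result is
\[
\sum_\eta\theta^{\Delta(\eta)}\ \le\ k\sum_\eta\theta^{\max\{|\eta|-e,\,0\}}\ \le\ k\,\theta^{-e}\sum_\eta\theta^{|\eta|}.
\]
Finally, $\theta^{\Delta(\eta)}=\max_{c}\theta^{|\eta-c|}$ and $\sum_\eta\theta^{|\eta|}=(1+\theta+\dots+\theta^{p-1})^N$.
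\end{proof}

\section{Products of sums of monomials: lower bounds}\label{sec:lower}

Here we apply Proposition~\ref{pro:criterion} to $G_{n,L,a}$ with $n\ge2$ and $L\ge2$. The sum in the criterion factors over the $a$ blocks of variables, so only one block needs to be analyzed. We estimate it in two ways, in Sections~\ref{subsec:threshold} and~\ref{subsec:long}, and transfer the results to the determinant, the permanent and $\IMM$ in Section~\ref{subsec:transfer}.

Index the coordinates of one block by $[n]\times[L]$. For $i\in[n]$, let $c_i\in(\Z/p\Z)^{nL}$ be the indicator vector of $\{(i,j):2\le j\le L\}$, and put
\[
\Phi(\theta)=\sum_{\eta\in(\Z/p\Z)^{nL}}\ \max_{i\in[n]}\ \pi_\theta(\eta-c_i).
\]

\begin{lemma}\label{lem:blocks}
For all $0<\theta<1$ we have $\bTF_t(G_{n,L,a})\ge\big(\theta^{\,pt-1}\,\Phi(\theta)\big)^a$.
\end{lemma}
\begin{proof}
For all $i_1,\dots,i_a\in[n]$,
\[
\frac{\partial^a\,G_{n,L,a}}{\partial x_{1,i_1,1}\cdots\partial x_{a,i_a,1}}=\prod_{b=1}^a\prod_{j=2}^Lx_{b,i_b,j}.
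\]
Thus Proposition~\ref{pro:criterion} applies with $C=\{c_1,\dots,c_n\}^a$. Both $C$ and $\pi_\theta$ are products over the blocks, so the sum in that proposition equals $\Phi(\theta)^a$.
\end{proof}

\subsection{Monomials of degree above $p$}\label{subsec:threshold}

The first estimate keeps only those $\eta$ for which some $c_i$ can be subtracted without reduction modulo $p$.

\begin{proof}[Proof of Theorem~\ref{thm:threshold}(ii)]
Let $\theta=n^{-1/(L-1)}$ and $\kappa=(1-1/p)^{L-1}$. Under $\pi_\theta$, a given coordinate is nonzero with probability
\[
\rho=\theta\cdot\frac{1+\theta+\dots+\theta^{p-2}}{1+\theta+\dots+\theta^{p-1}}\ \ge\ \theta\Big(1-\frac1p\Big),
\]
because $\theta^{p-1}$ is the smallest of the $p$ terms in the denominator.

Let $E_i$ be the event that $\eta_{ij}\ne0$ for all $2\le j\le L$. The events $E_1,\dots,E_n$ are independent, and each has probability $\rho^{L-1}\ge\kappa/n$. On $E_i$ we have $|\eta-c_i|=|\eta|-(L-1)$, so that $\pi_\theta(\eta-c_i)=n\,\pi_\theta(\eta)$. Consequently
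\[
\Phi(\theta)\ \ge\ n\Pr[E_1\cup\dots\cup E_n]\ \ge\ n\,(1-\exp(-\kappa))\ \ge\ n\kappa/2 ,
\]
where the last step uses $\kappa\le1$. Since $\theta^{p-1}n=n^{(L-p)/(L-1)}$, Lemma~\ref{lem:blocks} with $t=1$ gives the claim.
\end{proof}

\subsection{Long monomials}\label{subsec:long}

The bound just proved is useful when $n$ is large. To cover $n=2$ and factors of higher degree, we show that for large $L$ the $n$ translates of $\pi_\theta$ are almost disjoint. Their overlap is governed by the one-coordinate quantity
\[
\beta=\sum_{z\in\Z/p\Z}\sqrt{\pi_\theta(z)\,\pi_\theta(z-1)} .
\]

\begin{lemma}\label{lem:overlap}
We have $\Phi(\theta)\ge n-\binom n2\beta^{2(L-1)}$.
\end{lemma}
\begin{proof}
Nonnegative real numbers $y_1,\dots,y_n$ satisfy
\[
\max_iy_i\ \ge\ \sum_iy_i-\sum_{i<i'}\sqrt{y_iy_{i'}},
\]
because, if $y_1$ is the largest, then $y_i\le\sqrt{y_1y_i}$ for all $i>1$. Take $y_i=\pi_\theta(\eta-c_i)$ and sum over $\eta$. Each $y_i$ sums to $1$. For $i\ne i'$, the sum of $\sqrt{y_iy_{i'}}$ factors over the coordinates. A coordinate in which $c_i$ and $c_{i'}$ agree contributes the factor $1$. In the other $2(L-1)$ coordinates they differ by $\pm1$, and each of these contributes the factor $\beta$.
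\end{proof}

\begin{lemma}\label{lem:beta}
If $\theta=\exp(-2s)$ with $s>0$, then $-\ln\beta\ge\frac s2\tanh\big(\frac{ps}2\big)$.
\end{lemma}
\begin{proof}
Put $\sigma=\exp(-s)$, so that $\theta=\sigma^2$. Separating the term $z=0$ and summing the geometric series, we obtain
\[
\beta=\frac{\sigma^{p-1}+\sum_{z=1}^{p-1}\sigma^{2z-1}}{\sum_{z=0}^{p-1}\sigma^{2z}}
=\frac{\sigma^{p-1}(1-\sigma^2)+\sigma(1-\sigma^{2p-2})}{1-\sigma^{2p}}
=\frac{\sigma+\sigma^{p-1}}{1+\sigma^p}
=\frac{\cosh\big((\frac p2-1)s\big)}{\cosh\big(\frac p2s\big)}.
\]
Hence $-\ln\beta$ is the integral of $\tanh$ over the interval $[(\frac p2-1)s,\frac p2s]$. This interval has length $s$ and lies in $[0,\infty)$, where $\tanh$ is concave and nonnegative. So the integral is at least $s$ times the average of the two endpoint values, and thus at least $\frac s2\tanh(\frac{ps}2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}(iii)]
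Choose $s=\frac{\delta\ln n}{4pt}$ and $\theta=\exp(-2s)$. Then $\theta^{pt-1}\ge\theta^{pt}=n^{-\delta/2}$. Since $n\ge2$ and $\delta/t\le1$, the monotonicity and concavity of $\tanh$ give
\[
\tanh\Big(\frac{ps}2\Big)=\tanh\Big(\frac\delta t\cdot\frac{\ln n}8\Big)\ \ge\ \frac\delta t\tanh\Big(\frac{\ln2}8\Big)\ \ge\ 0.086\,\frac\delta t .
\]
The hypothesis on $L$ implies $L-1\ge99\,pt^2/\delta^3$. By Lemma~\ref{lem:beta},
\[
-\ln\beta^{2(L-1)}\ \ge\ (L-1)\,s\tanh\Big(\frac{ps}2\Big)\ \ge\ \frac{99\cdot0.086}{4}\cdot\frac{\ln n}\delta\ \ge\ \frac{2\ln n}\delta .
\]
It follows that
\[
\frac{n-1}2\,\beta^{2(L-1)}\ \le\ \frac12\,n^{1-2/\delta}\ \le\ 4^{-1/\delta}\ \le\ \frac\delta4 ,
\]
where we used $n\ge2$ and the inequality $4^y\ge4y$ for $y\ge1$.

By convexity, $2^{-\delta/2}\le1-(1-2^{-1/2})\delta\le1-\delta/4$ for $0\le\delta\le1$. Lemma~\ref{lem:overlap} now yields
\[
\Phi(\theta)\ \ge\ n(1-\delta/4)\ \ge\ n\cdot2^{-\delta/2}\ \ge\ n^{1-\delta/2}.
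\]
Therefore $\theta^{pt-1}\Phi(\theta)\ge n^{1-\delta}$, and Lemma~\ref{lem:blocks} completes the proof.
\end{proof}

\subsection{Determinant, permanent and iterated matrix multiplication}\label{subsec:transfer}

We use two standard restrictions.

\begin{lemma}\label{lem:restrictions}
Let $L\ge2$.
\begin{enumerate}
\item[(i)] If $m\ge aL$, then $G_{2,L,a}$ is a restriction of $\det_m$ and of $\per_m$.
\item[(ii)] If $d\ge aL$, then $G_{n,L,a}$ is a restriction of $\IMM_{n,d}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) For $b\in[a]$, form the $L\times L$ matrix with $x_{b1j}$ in position $(j,j)$, with $x_{b2j}$ in position $(j,j+1)$ taken cyclically, and with zeros elsewhere. Only the identity and one $L$-cycle contribute to its permanent, which is therefore the $b$-th factor of $G_{2,L,a}$. The same holds for its determinant after multiplying $x_{b21}$ by $(-1)^{L-1}$. Place these $a$ matrices and an identity matrix of size $m-aL$ along the diagonal.

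(ii) Assign $L$ consecutive matrices to each $b\in[a]$. The first has first row $(x_{b11},\dots,x_{bn1})$ and is zero elsewhere. For $1<j<L$, the $j$-th is $\operatorname{diag}(x_{b1j},\dots,x_{bnj})$. The last has first column $(x_{b1L},\dots,x_{bnL})^{\mathsf t}$ and is zero elsewhere. The only nonzero entry of their product is the $(1,1)$ entry, which is the $b$-th factor of $G_{n,L,a}$. Set the remaining $d-aL$ matrices equal to the identity.
\end{proof}

The following statement contains Theorem~\ref{thm:main} as the case $t=1$, since $B=G_{2,800p,a}$ has $1600pa$ variables.

\begin{theorem}\label{thm:general}
Let $L=800pt^2$ and $n\ge2$. Then $\bTF_t(G_{n,L,a})\ge n^{a/2}$, and
\[
\bTF_t({\det}_m)\ge2^{\frac12\lfloor m/L\rfloor},\qquad
\bTF_t(\per_m)\ge2^{\frac12\lfloor m/L\rfloor},\qquad
\bTF_t(\IMM_{n,d})\ge n^{\frac12\lfloor d/L\rfloor}.
\]
\end{theorem}
\begin{proof}
The first bound is Theorem~\ref{thm:threshold}(iii) with $\delta=1/2$. The others follow from Lemma~\ref{lem:restrictions} with $a=\lfloor m/L\rfloor$ or $a=\lfloor d/L\rfloor$. They are trivial when this number is zero.
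\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem~\ref{thm:imm}]
The first bound on $\bTF(\IMM_{n,d})$ is part of Theorem~\ref{thm:general}. For the second, take $L=2p$ in Theorem~\ref{thm:threshold}(ii). We have $(1-1/p)^{2p}\ge1/16$ and $p/(2p-1)\ge1/2$, so $\bTF(G_{n,2p,a})\ge(\sqrt n/32)^a$. Now apply Lemma~\ref{lem:restrictions}(ii).

For the circuit size, assume $p\le\sqrt d$. If $d\ge800p$, the first bound is at least $n^{d/(3200p)}$. If $d<800p$, the size is at least $n\ge n^{d/(3200p)}$, because $\IMM_{n,d}$ depends on at least $n$ variables.
\end{proof}

\begin{remark}
The only property of the factors used in Theorem~\ref{thm:rank} is that they lie in $K_{\le t}$. Any power of an affine linear polynomial lies in $K_{\le p-1}$, and so does any linear combination of such powers. Therefore Theorem~\ref{thm:general} with $t=p-1$ also bounds the top fan-in of $\Sigma\Pi\Sigma{\wedge}\Sigma$ circuits, whose factors are such linear combinations. This class contains the depth-five powering circuits that form the intermediate step of \cite{GKKS16}.
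\end{remark}

\section{Kumar's construction up to degree $p$}\label{sec:upper}

It remains to prove the upper bounds. Following Shpilka \cite{Shp02} and Kumar \cite{Kum20}, we realize a given form as the lowest-degree term of a product minus one. For multilinear forms this is possible in all degrees up to $p$.

\begin{lemma}\label{lem:kumar}
Let $Q\in\F[\x]$ be multilinear and homogeneous of degree $r$, where $1\le r\le p$, and let $Q$ have $M$ monomials. There is a product $T$ of at most $2^rp^2M$ affine linear polynomials, each in at most $r$ variables, such that
\[
T=1+Q+(\text{terms of degree greater than }r).
\]
\end{lemma}
\begin{proof}
For $S\subseteq[r]$ put $y_S=\sum_{i\in S}y_i$, and consider
\[
R=\prod_{S\subseteq[r]}(1+y_S)^{(-1)^{r-|S|}}\ \in\ \Z[[y_1,\dots,y_r]].
\]
Over $\Q$ we have
\[
\log R=\sum_{j\ge1}\frac{(-1)^{j-1}}j\sum_{S\subseteq[r]}(-1)^{r-|S|}\,y_S^{\,j}.
\]
By inclusion--exclusion, the inner sum consists of those terms of $(y_1+\dots+y_r)^j$ that involve every variable. It is zero for $j<r$ and equals $r!\,y_1\cdots y_r$ for $j=r$. Hence
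\[
R=1+(-1)^{r-1}(r-1)!\;y_1\cdots y_r+(\text{terms of degree greater than }r).
\]
This is an identity over $\Z$, so it holds over $\F$. Moreover $(r-1)!\ne0$ in $\F$, because $r\le p$.

Replace each exponent $-1$ in $R$ by $p^2-1$. This multiplies $R$ by factors $(1+y_S)^{p^2}=1+y_S^{p^2}$, which do not change the terms of degree at most $r$. The result is a product of at most $2^rp^2$ affine linear polynomials. By substituting variables for the $y_i$ and rescaling one of them, we can make its term of degree $r$ equal to any prescribed term of $Q$. Let $T$ be the product of these $M$ polynomials.
\end{proof}

If $f$ is homogeneous of degree $d$ and $H=f+(\text{terms of degree greater than }d)$, then $f\simeq\eps^{-d}H(\eps\x)$. Therefore
\begin{equation}\label{eq:lowest}
\bTF(f)\le\TF(H).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}(i)]
Apply Lemma~\ref{lem:kumar} to the $a$ factors of $G$, and call the resulting products $T_1,\dots,T_a$. The polynomial $H=\prod_b(T_b-1)$ has lowest-degree component $G$, and it expands into $2^a$ products. Now use \eqref{eq:lowest}.
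\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{thm:imm}]
Split the $d$ matrices into $a=\lceil d/p\rceil$ groups of at most $p$ consecutive matrices. Summing over the indices between the groups writes $\IMM_{n,d}$ as a sum of $n^{a-1}$ products $Q_1\cdots Q_a$. Here $Q_b$ is an entry of the product of the $b$-th group. It is multilinear, homogeneous of degree at most $p$, and has at most $n^{p-1}$ monomials.

Replace each $Q_b$ by $T_b-1$, with $T_b$ from Lemma~\ref{lem:kumar}, and expand. The resulting polynomial $H$ has lowest-degree component $\IMM_{n,d}$. It is a sum of at most $(2n)^a$ products, each with at most $D=a\,2^pp^2n^{p-1}$ nonconstant factors. By \eqref{eq:lowest}, $\bTF(\IMM_{n,d})\le(2n)^a$.

If $\F$ is infinite, choose distinct $\alpha_0,\dots,\alpha_D\in\F$. Since $\deg H\le D$, interpolation expresses every homogeneous component of $H$ as a linear combination of the polynomials $H(\alpha_0\x),\dots,H(\alpha_D\x)$. This gives an exact depth-three circuit for $\IMM_{n,d}$ with $O(pD^2(2n)^a)=n^{O(p+d/p)}$ wires. For $p\le\sqrt d$ this is $n^{O(d/p)}$.
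\end{proof}

\begin{remark}
The determinant $\det_m$ is a restriction of $\IMM_{n,m}$ with $n=O(m^2)$ \cite{MV97}. Hence $\bTF(\det_m)\le m^{O(\lceil m/p\rceil)}$. For $p\le m/800$, the exponent in the lower bound for the determinant in Theorem~\ref{thm:main} is thus optimal up to a factor $O(\log m)$. We do not know whether this factor can be removed.
\end{remark}

\end{document}
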